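\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\bL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\rH}{\mathrm H}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\pke}{\mathrm{pke}}
\newcommand{\cl}{\mathrm{cl}}
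\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Drig}{\mathbf D_{\rm rig}}
\newcommand{\BdR}{B_{\rm dR}^+}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\tS}{\widetilde S}
\newcommand{\lra}{\longrightarrow}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{A crystalline overconvergent Eichler-Shimura sequence.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction.}

This article is about the overconvergent Eichler-Shimura maps, Hodge-Tate and de Rham, studied by Andreatta and Iovita in \cite{AI}. We compute their kernels and cokernels for all weights and all finite slopes, and we show that both maps come from a single exact sequence of $(\varphi,\Gamma)$-modules.

Throughout, $p$ is an odd prime, $N\ge5$ is prime to $p$, and $Y$ is the open modular curve of level $\Gamma_1(N)\cap\Gamma_0(p)$. We put $C=\mathbb C_p$ and $G=\mathrm{Gal}(\overline\Q_p/\Q_p)$. Completed tensor products are over $\Q_p$, and $L_C=L\ho C$. Let $U=\Sp A$ be a connected affinoid open of the weight space, $k\colon\Z_p^\ast\to A^\ast$ its universal character and $u=k'(1)\in A$. Weights are written additively, and $(k)$ is the twist by $k\circ\chi$, where $\chi$ is the cyclotomic character. Let $h\ge0$ be such that slope $\le h$ decompositions exist over $U$ (see \S\ref{sec:coh}). For every $h$, every weight has such a neighbourhood $U$. We denote by
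$$V=\rH^1\bigl(Y_{\overline\Q_p},\bD(1)\bigr)^{\le h}$$
the slope $\le h$ cohomology of the sheaf of weight $k$ distributions. We denote by $S\subset M$ the $A$-modules of overconvergent cusp forms and modular forms of weight $k+2$ and slope $\le h$.

Andreatta, Iovita and Stevens \cite{AIS} defined a Galois and Hecke equivariant map $\Psi\colon V_C\to M_C$. The main theorems of \cite{AI} say that, if $h$ is an integer and $\prod_{i=0}^{h-1}(u-i)$ is a unit, then $\Psi$ is surjective, and so is a de Rham version $V\ho\BdR\to M\ho\BdR$ of it.

To say what happens in general we need three more objects. A point $\kappa\in U$ is {\it classical} if $j=u(\kappa)$ is an integer $\ge0$, i.e. if $\kappa(z)=z^j\psi(z)$ with $\psi$ of finite order. A subscript $\kappa$ denotes the fibre at $\kappa$. For classical $\kappa$ we set:
\begin{itemize}
\item $Q_\kappa=M_\kappa/M_\kappa^{\cl}$, where $M_\kappa^{\cl}$ is the subspace of classical forms;
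\item $S_\kappa^\ast=$ the space of overconvergent cusp forms of weight $z^{-j}\psi$ and slope $\le h-j-1$. With $\theta=q\,d/dq$, Coleman's operator $\theta^{j+1}$ embeds it in $S_\kappa$ (\cite{Co1}, \cite{Co2}).
\end{itemize}
Both vanish if $j+1>h$, hence for all but finitely many $\kappa$. Finally we set:
\begin{itemize}
\item $\tS=$ the module of those $F\in S\otimes_A\mathrm{Frac}(A)$ whose only poles are simple poles at classical points $\kappa$, with residue $\res_\kappa F:=\bigl((u-j)F\bigr)_\kappa$ in $\theta^{j+1}S_\kappa^\ast$.
\end{itemize}
Thus $\tS$ is projective and $\tS/S\cong\bigoplus_\kappa S^\ast_\kappa$. Sums over $\kappa$ always run over the classical points of $U$, and $j$ stands for $u(\kappa)$. Let $\cR_A$ be the Robba ring over $A$ and let $^\vee$ denote the $A$-dual. Our main result is:

\begin{theorem}\label{thm:main}
There is a canonical $(\varphi,\Gamma)$- and Hecke equivariant exact sequence
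$$0\lra\tS^\vee\otimes_A\cR_A(k+1)\stackrel{\alpha}{\lra}\Drig(V)\stackrel{\beta}{\lra}M\otimes_A\cR_A\lra\bigoplus_\kappa Q_\kappa\otimes_A\cR_A/t^{j+1}\lra0 .$$
The last map is the natural projection. Frobenius acts by $U_p^\vee\otimes\varphi$ on the first term and by $U_p^{-1}\otimes\varphi$ on the last two.
\end{theorem}

The Hecke action on $\tS^\vee$ is specified in \S\ref{sec:coh}. Critical slopes, weight one, Eisenstein systems and singular points of the eigencurve are all allowed. The consequences for the maps of \cite{AI} are as follows, where $B^+=\bigcap_n\varphi^n(B_{\rm cris}^+)$.

\begin{theorem}\label{thm:dR}
a) There is a Galois and Hecke equivariant exact sequence
$$0\lra S^\vee_C(k+1)\lra V_C\stackrel{\Psi}{\lra}M_C\lra\bigoplus_\kappa Q_\kappa\otimes_{\Q_p}C\lra0 .$$

b) The map $\Psi$ has a unique $A$-linear, $G$-equivariant lift $\rho\colon V\to M\ho\BdR$. It takes values in $M\ho B^+$ and satisfies $(1\otimes\varphi)\rho=(U_p\otimes1)\rho$.

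c) There is a Galois and Hecke equivariant exact sequence
$$0\lra\tS^\vee\ho\BdR(k+1)\lra V\ho\BdR\stackrel{\rho}{\lra}M\ho\BdR\lra\bigoplus_\kappa Q_\kappa\otimes_{\Q_p}\BdR/t^{j+1}\lra0 .$$
\end{theorem}

So a family of overconvergent forms lies in the image of $\Psi$ exactly when its specializations at classical weights are classical. Each of $\Psi$ and $\rho$ is surjective if and only if all the $Q_\kappa$ vanish. The hypothesis of \cite{AI} forces $Q_\kappa=0$ and $\tS=S$, and in that case we get short exact sequences. The cokernels at a single weight are obtained by specialization. We also obtain Eichler-Shimura {\it isomorphisms}, with no hypothesis on the weight or on the slope:

\begin{corollary}\label{cor:cris}
There are canonical Hecke equivariant isomorphisms
$$M^\vee\cong\mathbf D_{\rm cris}(V^\vee)=\mathbf D_{\rm dR}(V^\vee),\qquad \tS^\vee\cong\mathbf D_{\rm cris}\bigl(V(-k-1)\bigr)=\mathbf D_{\rm dR}\bigl(V(-k-1)\bigr),$$
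under which $\varphi$ corresponds to $U_p^\vee$.
\end{corollary}

Let us place these results among the earlier ones. In slope $0$, results of this kind go back to Ohta \cite{Oh}; see also \cite{Ca}. Those are integral, whereas we invert $p$ everywhere. Near a classical point of small slope, Loeffler and Zerbes \cite[\S6.4]{LZ} relate the triangulation to overconvergent forms by combining \cite{AIS} with \cite{Li}. The existence of crystalline periods on the eigencurve is due to Kisin \cite{Ki}. Liu \cite{Li} and Kedlaya, Pottharst and Xiao \cite[Prop.~6.4.5]{KPX} triangulate the rank two family on the normalized eigencurve and find the defect $t^{j+1}$ at points in the image of $\theta^{j+1}$. They do not identify the graded pieces with modular forms.

On the Hodge-Tate side, Chojecki, Hansen and Johansson \cite{CHJ} show, for Shimura curves, that the cokernel of $\Psi$ has zero-dimensional support. Rodr\'iguez Camargo \cite{RC} constructs the second Eichler-Shimura map and proves exactness near a classical weight in small slope. For a fixed weight, Pan \cite{P1} describes the Hodge-Tate-Sen decomposition of the highest weight vectors of completed cohomology; overconvergent forms modulo classical ones already appear there. For us Theorem \ref{thm:dR} a) is a step towards Theorem \ref{thm:main}.

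The proof does not use the surjectivity theorems of \cite{AI}. It has three ingredients.

\medskip
1) {\it Explicit cocycles.} The map $\Psi$ factors through the cohomology of a sheaf of analytic functions, and there we write down a class with prescribed image. The construction adapts the Mayer-Vietoris classes of Howe \cite{Ho}, which recover a form up to the factor $u+1$. We divide this factor out, which takes care of weight one, and we make the same construction for higher derivatives.

\medskip
2) {\it Fourier coefficients in period rings.} We restrict an \'etale class to the Tate curve and expand it in powers of $[q^\flat]$. This idea is taken from the Kirillov model of completed cohomology of Colmez and Wang \cite{CW}. In our setting the $n$-th coefficient is a distribution $\mu_n$, and the $q$-expansion of $\rho$ turns out to be
$$\sum_{n\ge0}\Bigl(\int_{\Z_p}[\epsilon]^{-nx}\,d\mu_n(x)\Bigr)q^n .$$
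The relation $\varphi=U_p$ can be read off from this formula.

\medskip
3) {\it A residue formula.} The analogue of $\rho$ for the dual of $V$ has simple poles at the classical weights, and the residue is given by $t^{j+1}\theta^{j+1}$. This is the origin of $\tS$. It is a counterpart in families of the description of the Fontaine operator by Pan \cite{P2} and Jiang \cite{Ji}, which we do not use.

\section{Preliminaries.}

We fix a basis $\epsilon=(\zeta_{p^n})_n$ of $\Z_p(1)$. We use it to trivialize Tate twists when the Galois action plays no role. The ring $A$ is a Dedekind domain, and the functions $u-i$ have simple zeros because $u$ is \'etale.

\subsection{Distributions and analytic functions.}

Let $\Sigma$ be the monoid of matrices $\gamma=\mat abcd\in\mathrm M_2(\Z_p)$ with $p\mid c$, $d\in\Z_p^\ast$ and $\det\gamma\ne0$, and let $\Iw$ be its group of units. Let $s\ge1$ be so large that $|p^su|<p^{-1/(p-1)}$ on $U$ and $k(z)=\exp(u\log z)$ on $1+p^s\Z_p$.

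We write $\bA[s]$, resp.~$\bA'[s]$, for the $A$-valued functions of $x\in\Z_p$, resp.~of $y\in p\Z_p$, which are analytic on discs of radius $p^{-s}$. We write $\bD[s]$ for the completed tensor product of $A$ with the dual of the space of such $\Q_p$-valued functions of $x$. We often omit $s$. The monoid $\Sigma$ acts on the left on $\bD$ and $\bA'$ by
$$\int f\,d(\gamma\mu)=\int k(cx+d)f\Bigl(\frac{ax+b}{cx+d}\Bigr)d\mu(x),\qquad(\gamma f)(y)=k(by+d)f\Bigl(\frac{ay+c}{by+d}\Bigr),$$
and dually on $\bA$. Stevens' kernel (see \cite{CHJ}) gives a $\Sigma$-equivariant map
$$\iota\colon\bD\lra\bA',\qquad(\iota\mu)(y)=\int k(1+xy)\,d\mu(x).$$
Let $f_i$ be the coefficient of $y^i$ in the Taylor series of $f\in\bA'$ at $0$, and let $\delta_i\in\bD$ be the $i$-th derivative at $0$. Then
\begin{equation}\label{eq:iota}
(\iota\mu)_i=\binom ui\int x^i\,d\mu,\qquad\iota\delta_i=u(u-1)\cdots(u-i+1)\,y^i .
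\end{equation}
Polynomials are dense in $\bA$ and $\bA'$ by Amice's theorem. In particular $\iota$ is injective.

For classical $\kappa$ put $\kappa^\ast=\kappa-2j-2$. By Bol's identity, $\partial=d/dy$ defines a $\Sigma$-equivariant map $\partial^{j+1}\colon\bA'_\kappa\to\bA'_{\kappa^\ast}\otimes\det^{j+1}$.

\subsection{Cohomology.}\label{sec:coh}

We use the model of $Y$ which classifies triples $(E,\mu_N\hookrightarrow E,H)$, with $H\subset E$ of order $p$. The bases $(e_1,e_2)$ of $T_pE$ such that $e_1$ generates $H$ form an $\Iw$-torsor. It turns representations of $\Iw$ into sheaves, and the standard representation gives $T_pE$.

Each of the modules $L$ above has a stable lattice $L^\circ$ such that an open subgroup of $\Iw$ acts trivially on $L^\circ/p^n$. Thus the geometric \'etale cohomology of $L$, written $\rH^i(Y,L)$, is defined and agrees with Betti cohomology. The fundamental group of $Y(\mathbb C)$ is free. Hence $\rH^i(Y,L)$ is computed by a complex $K^0(L)\to K^1(L)$ of finite sums of copies of $L$.

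For $L=\bD,\bA'$ the operator $U_p$, attached to $\mat p001$, lifts to a compact operator on $K^\bullet(L)$, functorially in $L$. We assume that these operators, and $U_p$ on overconvergent modular and cusp forms, have slope $\le h$ decompositions over $U$. The slope $\le h$ parts do not depend on $s$. We refer to \cite[\S\S2--3]{Ha}, \cite{AIS} and \cite{RC} for this formalism. Besides $V$ we consider the finite $A$-modules with continuous $G$-action
$$V'=\rH^1\bigl(Y,\bA'(1)\bigr)^{\le h},\qquad W=\rH^1_c\bigl(Y,\bA'(1)\bigr)^{\le h}.$$

The Hecke operators are $U_p$, the $T_\ell$ for $\ell\nmid Np$, and the diamond operators. For such a $T$, let $T^\ast$ be the conjugate of the transposed correspondence by the Atkin-Lehner automorphism $w_p\colon(E,H)\mapsto(E/H,E[p]/H)$. It differs from $T$ by a diamond operator. We let $T$ act on $S^\vee$ and $\tS^\vee$ by the transpose of $T^\ast$.

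\begin{lemma}\label{lem:basic}
a) The modules $V$ and $W$ are projective and their formation commutes with specialization. There is a perfect $G$-equivariant pairing $V\times W\to A(k+1)$ for which $T$ is adjoint to $T^\ast$.

b) The map $\iota\colon V\to V'$ is injective. Its cokernel is killed by $\Pi=\prod_{i=0}^{i_0}(u-i)$ for some integer $i_0\ge h$.
\end{lemma}

\begin{proof}
a) A distribution fixed by $x\mapsto x+1$ kills all polynomials, so $\rH^0(Y,\bD_\kappa)=0$ for every $\kappa\in U$. Therefore $K^0(\bD)^{\le h}\to K^1(\bD)^{\le h}$ is a split injection of finite projective modules, with cokernel $V(-1)$. The dual complex computes the slope $\le h$ homology of $\bA$. So $\rH^1_c(Y,\bA)^{\le h}$, formed with the adjoint of $U_p$, is Poincar\'e dual to $V$, compatibly with specialization.

Sections of $\bA$ are functions of weight $k$ on $\{v\in T_pE:v\bmod p\notin H\}$. Sections of $\bA'$ are functions of weight $k$ on the covectors $\Z_p^\ast\cdot(y,1)$. By the Weil pairing, sections of $\bA'(-k)$ are then functions of weight $k$ on $\{v\in T_pE:v\bmod p\mbox{ generates }H\}$. The dual of $E\to E/H$ maps the first set for $E/H$ bijectively onto the last set for $E$. Hence $w_p^\ast\bA[s]\cong\bA'[s+1](-k)$, and so $V^\vee\cong W(-k-1)$.

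b) The slope $\le h$ projections of the vectors with polynomial entries span a dense submodule of the finite module $K^i(\bA')^{\le h}$. So finitely many of them generate it. By (\ref{eq:iota}), the injection $\iota\colon K^i(\bD)^{\le h}\to K^i(\bA')^{\le h}$ has cokernel killed by $\Pi$ when $i_0$ is large. Thus $\Pi$ kills $V'/\iota V$ and $V[1/\Pi]\cong V'[1/\Pi]$. As $V$ is torsion free, $\iota$ is injective on it.
\end{proof}

We fix such a $\Pi$ from now on.

\subsection{Period rings and $(\varphi,\Gamma)$-modules.}\label{sec:periods}

By Tate's theorem $A_C^G=A$, and for every open subgroup $G'\subset G$ we have
\begin{equation}\label{eq:tate}
A_C(i)^{G'}=0\quad(i\ne0),\qquad A_C(i-k)^{G'}=0\quad(i\in\Z).
\end{equation}
For the second formula, specialize at the Zariski dense set of points where $u\notin\Z$.

For $r>0$ consider the norm $|\sum[x_n]p^n|_r=\sup_n|x_n|^{1/r}p^{-n}$ on $A_{\rm inf}[1/p,1/[p^\flat]]$. It satisfies $|\varphi b|_{pr}=|b|_r$. For a compact interval $I\subset(0,\infty)$ with rational ends, let $B_I$ be the completion for the norms with $r\in I$, and put $B=\varprojlim_IB_I$. Then $B^+$ is the closure of $A_{\rm inf}[1/p]$ in $B$. It consists of the elements with non-negative Newton polygon \cite[Prop.~1.10.7]{FF}. In particular, for $b\in B$,
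\begin{equation}\label{eq:Bplus}
\liminf_{r\to0}|b|_r^r\le1\quad\Longrightarrow\quad b\in B^+ .
\end{equation}
If $1\in I$ then $B_I$ embeds in $\BdR$, and we write $\vartheta\colon B_I\to C$ for Fontaine's map. By definition $A\ho\BdR=\varprojlim_mA\ho(\BdR/t^m)$. Expansion in an orthonormal basis of $A$ shows that it contains $A\ho B$.

The ring $\cR_A$ is the union, for $r\to1$, of the rings of functions on the smooth connected quasi-Stein surfaces $Z_r=U\times\{r\le|\pi|<1\}$. The divisor of $t=\log(1+\pi)$ is the union of the curves $\Sp A_n$ for large $n$, where $A_n=A\otimes\Q_p(\zeta_{p^n})$. The completion of $Z_r$ along $\Sp A_n$ is $A_n[[t]]$. The ring $A\ho\BdR$ is faithfully flat over $A_n[[t]]$, since $A_C$ is so over $A_n$.

Let $L$ be a finite projective $A$-module with a continuous $G$-action. We use two results.
\begin{itemize}
\item[(P1)] (\cite{BC}, \cite[\S2]{Bv}) The module $\Drig(L)$ comes from a $\Gamma$-equivariant vector bundle on some $Z_r$, compatibly with duals and tensor products. For large $n$, the map $\varphi^{-n}$ identifies its completion along $\Sp A_n$, extended to $A\ho\BdR$, with $L\ho\BdR$.
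\item[(P2)] (\cite[\S1.1]{Bv}) We have $\mathbf D_{\rm cris}(L)=\Drig(L)[1/t]^\Gamma$ inside $(L\ho\widetilde B^\dagger_{\rm rig})[1/t]$.
\end{itemize}

\section{The modular curve setting.}

Let $\cX$ be the log adic space over $C$ attached to the compactification of $Y$. Let $\cX_\infty\to\cX$ be the perfectoid $\Iw$-torsor of bases $(e_1,e_2)$ \cite{Sc}. The Hodge-Tate map $\HT\colon T_pE\to\omega$ and the Weil pairing define
$$\fs=\HT(e_2),\qquad\fz=\HT(e_1)/\HT(e_2),\qquad\langle e_1,e_2\rangle=\epsilon^{\fd}.$$
For $\gamma\in\Iw$ we have
\begin{equation}\label{eq:action}
\gamma\fs=(b\fz+d)\fs,\qquad\gamma\fz=\frac{a\fz+c}{b\fz+d},\qquad\gamma\fd=\det(\gamma)\fd .
\end{equation}
On the Tate curve with the basis $(\epsilon,q^\flat)$ we have $\fz=0$. We fix the signs so that there $\fd=1$ and $\fs$ is the canonical differential.

The condition $\mathrm{dist}(\fz,p\Z_p)\le p^{-s}$ defines an affinoid perfectoid $\cX_\infty^{(s)}$. It is the preimage of a strict neighbourhood $\cX^{(s)}\subset\cX$, defined over $\Q_p$, of the ordinary locus where $H$ is canonical. By \cite[Thm.~1.1]{CHJ}, a form of weight $k$ on $\cX^{(s)}$ is an $\Iw$-invariant expression $F\fs^k$. This means that $F\in A\ho\widehat\cO(\cX_\infty^{(s)})$ and $\gamma F=k(b\fz+d)^{-1}F$. The same rule defines the sheaf $\widehat\omega^k$ on the pro-Kummer \'etale site $\cX^{(s)}_\pke$. We write $a_n(F)$ for the coefficients of the $q$-expansion.

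The section $e_2\fs^{-1}$ of $T_pE\otimes\widehat\omega^{-1}$ lifts $1$, and
$$(\gamma-1)(e_2\fs^{-1})=\frac b{b\fz+d}\,(e_1-\fz e_2)\,\fs^{-1}.$$
So the class $\eta\in\rH^1\bigl(\cX^{(s)}_\pke,\widehat\omega^{-2}(1)\bigr)$ of the Hodge-Tate sequence is represented by
\begin{equation}\label{eq:eta}
\eta(\gamma)=\frac{\fd\,b}{b\fz+d}\,\fs^{-2}.
\end{equation}
We recall three facts, all of which can be found in \cite{RC}.
\begin{itemize}
\item[(F1)] (Primitive comparison, \cite[Thm.~6.2.1]{DLLZ}.) For $L=\bD,\bA'$ we have a Galois and Hecke equivariant isomorphism $\rH^1(Y,L_C)\cong\rH^1(\cX_\pke,L\ho\widehat\cO)$.
\item[(F2)] (See also \cite[\S4]{AI}.) Multiplication by $\eta$ is a Galois and Hecke equivariant isomorphism $\rH^0(\cX^{(s)},\omega^{k+2})\cong\rH^1\bigl(\cX^{(s)}_\pke,\widehat\omega^k(1)\bigr)$.
\item[(F3)] (Faltings \cite{Fa}.) On a modular curve of any neat level and for any integer $j\ge0$, the map $\Sym^j\HT$ and $\eta$ induce a surjection from $\rH^1\bigl(\Sym^jT_pE(1)\bigr)\otimes C$ to the classical forms of weight $j+2$.
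\end{itemize}
On $\cX^{(s)}$ the rule $f\mapsto f(\fz)\fs^k$ is a map of sheaves $\bA'[s]\ho\widehat\cO\to\widehat\omega^k$, compatible with isogenies. By (F1) and (F2) it induces a Galois and Hecke equivariant map
$$\Psi'\colon\rH^1\bigl(Y,\bA'_C(1)\bigr)\lra\rH^0(\cX^{(s)},\omega^{k+2}).$$
The map of \cite{AIS} and \cite{AI} is induced by $\mu\mapsto\fs^k\int k(1+x\fz)\,d\mu$. In other words, $\Psi=\Psi'\circ\iota$. We also write $\Psi'$ for the composite with $\rH^1_c\to\rH^1$.

The pro-Kummer \'etale cohomology of a cusp, viewed as a log point, is the cohomology of its inertia group. So a class in $\rH^1(Y,\bA'_C)$ comes from $\rH^1_c$ if and only if its pull-back to every cusp vanishes. At a cusp of $\cX^{(s)}$ inertia acts through a conjugate of $\mat1{\Z_p}01$, and $\eta$ is non-zero there by (\ref{eq:eta}). Hence $\Psi'$ maps $\rH^1_c$ to cusp forms.

For classical $\kappa$ we put $\Psi^\ast_\kappa=\Psi'_{\kappa^\ast}\circ\partial^{j+1}$. It satisfies $\Psi^\ast_\kappa U_p=p^{j+1}U_p\Psi^\ast_\kappa$, so it restricts to a map
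$$\Psi_\kappa^\ast\colon W_\kappa\otimes C\lra S^\ast_\kappa\otimes C .$$

\section{The Hodge-Tate sequence.}

\subsection{Explicit cocycles.}

The next statement and its proof are valid over $A$ and over its residue fields.

\begin{proposition}\label{prop:cocycle}
Let $j\ge-1$ be any integer and $F$ a form of weight $k-2j$ on $\cX^{(s)}$. There is a class $\xi_F\in\rH^1(Y,\bA'[2s]_C)$ whose restriction to $\cX^{(s)}$ is represented by a cocycle $c_F$ on $\Iw$ with the following expansion at $y=\fz$:
\begin{equation}\label{eq:leading}
c_F(\gamma)=F\,\fd^{-j}\frac b{b\fz+d}\,(y-\fz)^{j+1}+O\bigl((y-\fz)^{j+2}\bigr).
\end{equation}
If $F$ is a cusp form, then $\xi_F$ comes from $\rH^1_c$.
\end{proposition}

\begin{proof}
View elements of $\bA'[s]\ho\widehat\cO(\cX_\infty^{(s)})$ as functions of $y$ and of a point of $\cX_\infty^{(s)}$. The locus $|y-\fz|\le p^{-s}$ is open, closed and $\Iw$-stable. All formulas below refer to this locus, and we extend by zero outside it. Put
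$$w=\frac{y-\fz}{\fd},\qquad g=Fw^j,\qquad r_\gamma=\frac{by+d}{b\fz+d}=1+\frac{b(y-\fz)}{b\fz+d}.$$
Let $\Iw$ act on $w$ and $r_\gamma$ in weight $0$, and on $g$ in weight $k$. We have $|r_\gamma-1|\le p^{-s}$, and (\ref{eq:action}) gives
$$\gamma w=\frac w{(by+d)(b\fz+d)},\qquad\gamma g=r_\gamma^{\,u-j}g,\qquad r_{\gamma\gamma'}=r_\gamma\cdot\gamma(r_{\gamma'}).$$
For $|X-1|\le p^{-s}$ consider the convergent series
$$\cE(X)=\sum_{m\ge1}\frac{(u-j)^{m-1}(\log X)^m}{m!}.$$
It equals $(X^{u-j}-1)/(u-j)$ when $u-j$ is invertible, and in all cases
$$\cE(XX')=\cE(X)+X^{u-j}\cE(X').$$
Define $c_F(\gamma)=g\,\cE(r_\gamma)$. Since $\cE(r_\gamma)$ is divisible by $y-\fz$, this has no pole even for $j=-1$. The identities above show that $c_F$ is a continuous cocycle satisfying (\ref{eq:leading}). It defines a class on $\cX^{(s)}_\pke$.

Let $\cX'\subset\cX$ be the open subspace whose preimage in $\cX_\infty$ is defined by $|\fz-y_0|\ge p^{-s}$ for all $y_0\in p\Z_p$. Then $\cX=\cX^{(s)}\cup\cX'$. We claim that the class of $c_F$ vanishes on $\cX^{(s)}\cap\cX'$ once the coefficients are enlarged to $\bA'[2s]$.

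The preimage of this intersection is affinoid perfectoid. On it, functions and sections of $\omega$ of finite level are dense \cite[Thm.~IV.1.1]{Sc}. On each disc $|y-y_0|\le p^{-2s}$ with $y_0\in p\Z_p$ we have $|w|=p^{-s}$, and $w$ differs by at most $p^{-2s}$ from $(y_0-\fz)/\fd$. So there are a function $w_0$, locally constant in $y$, and a generator $\fs_0$ of $\omega$, both fixed by an open subgroup $\Iw'\subset\Iw$, such that
$$\tau=\frac{w\,\fs^2}{w_0\,\fs_0^2}\quad\mbox{satisfies}\quad|\tau-1|\le p^{-s}.$$
For $\gamma\in\Iw'$ we have $\gamma\tau=\tau/r_\gamma$. The element $g$ is now regular, and
$$(1-\gamma)\bigl(g\,\cE(\tau)\bigr)=g\bigl(\cE(\tau)-r_\gamma^{\,u-j}\cE(\tau/r_\gamma)\bigr)=c_F(\gamma).$$
Restriction to $\Iw'$ is injective on cohomology with rational coefficients, so the claim follows.

By the Mayer-Vietoris sequence and (F1), there is a class $\xi_F$ equal to $[c_F]$ on $\cX^{(s)}$ and to $0$ on $\cX'$. If $F$ is a cusp form, the pull-back of $\xi_F$ to every cusp is zero.
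\end{proof}

\begin{corollary}\label{cor:onto}
The maps $\Psi'\colon V'_C\to M_C$ and $\Psi'\colon W_C\to S_C$ are surjective. So is $\Psi^\ast_\kappa\colon W_\kappa\otimes C\to S^\ast_\kappa\otimes C$ for every classical $\kappa$.
\end{corollary}

\begin{proof}
Compare (\ref{eq:leading}) with (\ref{eq:eta}). For $j=-1$ we get $\Psi'(\xi_F)=F$. In weight $\kappa$ and for $j=u(\kappa)$ we get $\Psi_\kappa^\ast(\xi_F)=(j+1)!\,F$. Now apply the slope $\le h$ projector to $\xi_F$, or to a lift of $\xi_F$ to $\rH^1_c$.
\end{proof}

\subsection{Classical weights.}\label{sec:classical}

\begin{lemma}\label{lem:classical}
For classical $\kappa$, the image of $\Psi_\kappa\colon V_\kappa\otimes C\to M_\kappa\otimes C$ is $M_\kappa^{\cl}\otimes C$.
\end{lemma}

\begin{proof}
Let $Y_s$ be the curve of level $\Gamma_1(N)\cap\Gamma_0(p^s)$, with group $\Iw_s\subset\Iw$. The pull-back $\rH^1(Y,\bD_\kappa)\to\rH^1(Y_s,\bD_\kappa)$ is an isomorphism in finite slope, because $U_p^{s-1}$ lowers the level from $p^s$ to $p$. The character $\psi$ is trivial on $1+p^s\Z_p$. So the moments of degree $\le j$ define an $\Iw_s$-equivariant surjection
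$$\bD_\kappa\lra\bL:=\Sym^jT_pE\otimes\psi(d).$$
It is surjective on $\rH^1(Y_s,-)$, as $\rH^2$ vanishes.

The space $\cX^{(s)}$ is also the quotient of $\{|\fz|\le p^{-s}\}$ by $\Iw_s$, and on this locus $\kappa(1+x\fz)=(1+x\fz)^j$. Hence $\Psi_\kappa$ is the composite of the two maps above with the $\psi$-part of the surjection (F3) in level $\Gamma_1(Np^s)$. All these maps commute with $U_p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dR} a).}

By Corollary \ref{cor:onto} and Lemma \ref{lem:basic} b), the cokernel of $\Psi=\Psi'\iota$ is killed by $\Pi$. As $\Pi$ has simple zeros, this cokernel is the sum of the cokernels of the $\Psi_\kappa$ over the zeros $\kappa$ of $\Pi$. By Lemma \ref{lem:classical} it is $\bigoplus_\kappa Q_\kappa\otimes C$.

The transpose of the surjection $\Psi'\colon W_C\to S_C$ is a split injection $S_C^\vee(k+1)\to V_C$. Its composite with $\Psi$ is zero by (\ref{eq:tate}). Its cokernel is projective, and by Proposition \ref{prop:rank} it has the same rank as $M_C$. This cokernel surjects onto $M_C$ after inverting $\Pi$, so it injects into $M_C$. \qed

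\medskip
Put $M^0=\ker(M\to\bigoplus_\kappa Q_\kappa)$. We have obtained two mutually dual exact sequences:
\begin{equation}\label{eq:two}
0\to S_C^\vee(k+1)\to V_C\to M^0_C\to0,\qquad0\to(M^0)^\vee_C(k+1)\to W_C\to S_C\to0 .
\end{equation}

\begin{lemma}\label{lem:unique}
Let $L$ be $V$ or $W$ and let $G'\subset G$ be an open subgroup.

a) Every $A$-linear, $G'$-equivariant map $L\to(A\ho\BdR)[1/t]$ takes values in $A\ho\BdR$. It is zero if it is zero modulo $t$.

b) For classical $\kappa$, every $\Q_p$-linear, $G'$-equivariant map $L_\kappa\to t^{j+2}\BdR$ is zero.
\end{lemma}

\begin{proof}
The leading term of a non-zero map as in a) is a non-zero equivariant map $L_C\to A_C(i)$ for some $i$. By (\ref{eq:two}) and (\ref{eq:tate}) this forces $i=0$. For b) argue in the same way with the fibres of (\ref{eq:two}) at $\kappa$, which force $i\in\{0,j+1\}$.
\end{proof}

\section{The crystalline comparison.}

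\subsection{Fourier coefficients of \'etale classes.}

Let $\Delta$ be the circle $|q|=|p|$ over $\Q_p$. It maps to $Y$ by means of the Tate curve $(\mathbb G_m/q^\Z,\mu_N,\mu_p)$, and $\Delta_C$ lands in every $\cX^{(s)}$. Let $\widetilde\Delta\to\Delta_C$ be the perfectoid cover obtained by adjoining $q^\flat=(q^{1/p^n})_n$. Its group is $\Z_p(1)$, with generator $\sigma\colon q^\flat\mapsto\epsilon q^\flat$. In the basis $(\epsilon,q^\flat)$, the element $\sigma$ acts on $T_pE$ by $\mat1101$.

The relative period sheaf $\bB_I$ is acyclic on affinoid perfectoids (see \cite[\S8]{LB}). Its sections over $\widetilde\Delta$ are the series $\sum_{m\in\Z[1/p]}b_m[q^\flat]^m$ with $b_m[p^\flat]^m\to0$ in $B_I$. For $L=\bD,\bA'$ the sheaf $L\ho\bB_I$ is acyclic on $\widetilde\Delta$ as well, since $L\ho-$ is exact on Banach spaces. We get a map
$$\rH^1(Y,L)\lra\rH^1\bigl(\Delta_{C,\text{pro\'et}},L\ho\bB_I\bigr)=\rH^1\bigl(\Z_p(1),L\ho\bB_I(\widetilde\Delta)\bigr).$$
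Evaluating a cocycle at $\sigma$, we attach to $\xi\in\rH^1(Y,L)$ a series
\begin{equation}\label{eq:series}
\sum_{m\in\Z[1/p]}v_m[q^\flat]^m,\qquad v_m\in L\ho B_I,
\end{equation}
which is well defined modulo the image of $\sigma-1$.

\begin{definition}
Let $n\ge0$ be an integer. Let $R$ be $B_I$, or a quotient $\BdR/t^m$ of $B_I$. An {\it $n$-functional} is a continuous $A$-linear map $\lambda\colon L\to A\ho R$ such that $\lambda\bigl(\mat1101v\bigr)=[\epsilon]^{-n}\lambda(v)$. We extend it $B_I$-linearly and put $a_\lambda(\xi)=\lambda(v_n)$.
\end{definition}

This is well defined, because a coboundary changes $v_n$ by an element $\bigl([\epsilon]^n\mat1101-1\bigr)v$, which $\lambda$ kills.

On $\widetilde\Delta$ we have $\fz=0$, $\fd=1$ and $\eta(\sigma)=\fs^{-2}$. So for $L=\bA'$ the definitions of $\Psi'$ and $\Psi_\kappa^\ast$ give
\begin{equation}\label{eq:qexp}
a_n(\Psi'\xi)=(\vartheta v_n)(0),\qquad a_n(\Psi^\ast_\kappa\xi_\kappa)=\bigl(\partial^{j+1}\vartheta v_n\bigr)_\kappa(0).
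\end{equation}

\subsection{Proof of Theorem \ref{thm:dR} b).}

Uniqueness follows from Lemma \ref{lem:unique} a). We prove existence.

Given $I$, for large $s$ the function $x\mapsto[\epsilon]^x\in B_I$ is analytic on discs of radius $p^{-s}$. Then
$$\lambda_n(\mu)=\int[\epsilon]^{-nx}\,d\mu(x)$$
is an $n$-functional on $\bD[s]$. As $V$ does not depend on $s$, the maps $a_{\lambda_n}$ for varying $I$ define an $A$-linear map $\mathbf a_n\colon V\to A\ho B$. It has three properties.

\smallskip
i) {\it It is $G$-equivariant.} Let $G$ act on $\widetilde\Delta$ fixing $q^\flat$. Then $g\in G$ acts on $\bD$ by $\mat{\chi(g)}001$, and $g[\epsilon]=[\epsilon]^{\chi(g)}$. So the map sending (\ref{eq:series}) to $\lambda_n(v_n)$ is equivariant for $\Z_p(1)\rtimes G$. The map $\mathbf a_n$ is the induced map to $\rH^1\bigl(\Z_p(1),A\ho B_I\bigr)(1)=A\ho B_I$.

\smallskip
ii) {\it We have $\vartheta\circ\mathbf a_n=a_n\circ\Psi$.} This follows from (\ref{eq:qexp}), since $\vartheta\lambda_n(\mu)=\int d\mu=(\iota\mu)(0)$.

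\smallskip
iii) {\it We have $\varphi\circ\mathbf a_n=\mathbf a_{pn}$.} The map $\varphi\colon\bD\ho\bB_I\to\bD\ho\bB_{pI}$ is the identity on $\bD$. So $\xi$ is also represented by $\sum\varphi(v_m)[q^\flat]^{pm}$, and $\lambda_{pn}(\varphi v_n)=\varphi\lambda_n(v_n)$.

\smallskip
The $q$-expansion is injective on every fibre $M_\kappa$, so the $a_n$ generate $M^\vee$. As $M$ is projective, there are $F_n\in M$, almost all zero, such that $F=\sum_na_n(F)F_n$ for all $F\in M$. Define
$$\rho=\sum_nF_n\otimes\mathbf a_n\colon V\lra M\ho B .$$
By i) and ii) this is an equivariant lift of $\Psi$. For every $n$ and every Hecke operator $T$, the maps $a_n\rho-\mathbf a_n$ and $\rho T-T\rho$ vanish modulo $t$ in $\BdR$. By Lemma \ref{lem:unique} a) they vanish. So $\rho$ is Hecke equivariant and $\rho(\xi)$ has $q$-expansion $\sum\mathbf a_n(\xi)q^n$. Since $a_n\circ U_p=a_{pn}$, property iii) gives $\varphi\rho=U_p\rho$.

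Finally, $|\rho(\xi)|_{r/p}=|\varphi\rho(\xi)|_r\le\Vert U_p\Vert\,|\rho(\xi)|_r$. So $|\rho(\xi)|_{p^{-m}}$ grows at most exponentially in $m$. By (\ref{eq:Bplus}), the coordinates of $\rho(\xi)$ in an orthonormal $\Q_p$-basis of $M$ lie in $B^+$. Hence $\rho(\xi)\in M\ho B^+$. \qed

\subsection{The residue formula.}

By Lemma \ref{lem:basic} b) we may form the composite
$$\rho'\colon W\lra V'\stackrel{\iota^{-1}}{\lra}\Pi^{-1}V\stackrel{\rho}{\lra}\Pi^{-1}M\ho B^+ .$$
It is Galois and Hecke equivariant, it satisfies $\varphi\rho'=U_p\rho'$, and $\vartheta\rho'=\Psi'$. The module $M/S$ is torsion free and $\Psi'(W)\subset S_C$. So Lemma \ref{lem:unique} a) shows that $\rho'$ takes values in $\Pi^{-1}S\ho B^+$. At each classical $\kappa$ it has a residue $\res_\kappa\rho'\colon W_\kappa\to S_\kappa\otimes\BdR$.

\begin{proposition}\label{prop:residue}
For every classical $\kappa$ we have
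$$\res_\kappa\rho'\equiv\frac{(-t)^{j+1}}{j!\,(j+1)!}\;\theta^{j+1}\circ\Psi_\kappa^\ast\pmod{t^{j+2}}.$$
The map $\rho'$ takes values in $\tS\ho B^+$. The $\BdR$-span of the image of $\res_\kappa\rho'$ is $\theta^{j+1}S^\ast_\kappa\otimes t^{j+1}\BdR$.
\end{proposition}

\begin{proof}
Put $\Pi_j=u(u-1)\cdots(u-j)$ and $R=\BdR/t^{j+2}$. For $n\ge0$ define $\lambda'\colon\bA'\to A\ho R$ by
$$\lambda'(f)=\sum_{i=0}^{j+1}\Bigl(\prod_{l=i}^{j}(u-l)\Bigr)(-nt)^if_i .$$
In $R$ we have $[\epsilon]^{-nx}=\sum_{i\le j+1}(-ntx)^i/i!$, so (\ref{eq:iota}) gives $\lambda'\circ\iota=\Pi_j\lambda_n$. Thus $\lambda'$ satisfies the equation of an $n$-functional on $\iota(\bD)$. It then satisfies it on polynomials, by (\ref{eq:iota}) and because $A\ho R$ has no $A$-torsion. By density $\lambda'$ is an $n$-functional.

We have $a_{\lambda'}\circ\iota=\Pi_j\mathbf a_n$ on $V$, and therefore
$$a_{\lambda'}(\xi)\equiv\Pi_j\,a_n(\rho'\xi)\pmod{t^{j+2}}\qquad(\xi\in W).$$
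Specialize at $\kappa$. The right side becomes $j!\,a_n(\res_\kappa\rho'(\xi_\kappa))$. In $\lambda'$ only the term $i=j+1$ survives. By (\ref{eq:qexp}) the left side becomes $(-nt)^{j+1}a_n(\Psi^\ast_\kappa\xi_\kappa)/(j+1)!$. This proves the congruence.

The composite of $\res_\kappa\rho'$ with the projection to $(S_\kappa/\theta^{j+1}S_\kappa^\ast)\otimes\BdR$ is thus zero modulo $t^{j+2}$. By Lemma \ref{lem:unique} b) it is zero. So $\rho'$ takes values in $\tS\ho B^+$. The last assertion follows from the congruence, the surjectivity of $\Psi^\ast_\kappa$ (Corollary \ref{cor:onto}) and Nakayama's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and of Theorem \ref{thm:dR} c).}

We need two elementary remarks. For a finite $A$-module $L$ put $L_n=L\otimes_AA_n$.

\begin{lemma}\label{lem:gamma}
a) Let $\Gamma$ act trivially on $L$. Every $\Gamma$-stable $A_n[[t]]$-submodule $J\subset L_n[[t]]$ has the form $\prod_iJ_it^i$, for $A_n$-submodules $J_0\subset J_1\subset\cdots$ of $L_n$.

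b) Let $\mathcal F$ be a $\Gamma$-equivariant coherent sheaf on $Z_r$ whose completion along some $\Sp A_n$ is killed by a power of $t$. Then $\mathcal F$ is supported on $t=0$.
\end{lemma}

\begin{proof}
a) The module $J$ is $t$-adically closed. A non-trivial element of $\Gamma$ fixing $\zeta_{p^n}$ acts on the $L_nt^i$ by pairwise distinct scalars.

b) The support of $\mathcal F$ meets the annulus above any point of $U$ in a $\Gamma$-stable analytic subset. By hypothesis this subset is proper, so it is finite on each circle. The group $\Gamma$ preserves circles, and a point has finite orbit only if $1+\pi$ is a root of unity.
\end{proof}

\noindent{\bf Step 1.} {\it The maps.} By Theorem \ref{thm:dR} b), $\rho$ is an element of $\mathbf D_{\rm cris}\bigl(\Hom_A(V,M)\bigr)$. By (P2) it is a $\Gamma$-equivariant map $\beta\colon\Drig(V)\to M\otimes_A\cR_A[1/t]$. Under (P1) its completion along $\Sp A_n$ becomes $\varphi^{-n}\rho=U_p^{-n}\rho$. This has no pole, so $\beta$ takes values in $M\otimes_A\cR_A$. The relation $\varphi\rho=U_p\rho$ says that $\beta\varphi=(U_p^{-1}\otimes\varphi)\beta$.

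In the same way $\rho'$ gives $\beta'\colon\Drig(W)\to\tS\otimes_A\cR_A$. We define $\alpha$ as the transpose of $\beta'$ for the pairing of Lemma \ref{lem:basic}. The maps $\alpha$ and $\beta$ have the stated equivariance properties.

We view all these as maps of vector bundles on $Z_r$, with $r$ close to $1$. The operator $U_p$ is an automorphism of $M$, $M^0$, $S$ and $\tS$, so the factors $U_p^{-n}$ do not affect the kernels and images below. By faithful flatness these may be computed over $A\ho\BdR$.

\medskip
\noindent{\bf Step 2.} {\it The image of $\beta'$.} Let $J'=\prod J'_it^i\subset\tS_n[[t]]$ be the image of the completion of $\beta'$ along $\Sp A_n$. By Corollary \ref{cor:onto} we have $J'_0=S_n$. By Proposition \ref{prop:residue} the image of $J'$ in $(\tS/S)_n[[t]]$ is $\bigoplus_\kappa t^{j+1}(S_\kappa^\ast)_n[[t]]$. Hence
\begin{equation}\label{eq:cokerprime}
\tS_n[[t]]/J'\cong\bigoplus_\kappa(S^\ast_\kappa)_n[t]/t^{j+1}.
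\end{equation}
By Lemma \ref{lem:gamma} b), $\beta'$ is surjective outside the discrete subset $\{\Pi=t=0\}$ of $Z_r$.

\medskip
\noindent{\bf Step 3.} {\it Exactness at the first two terms.} By Step 2 the map $\alpha$ is injective, and its cokernel is locally free outside a discrete set. At a point of this set the cokernel has projective dimension $\le1$ over a regular local ring of dimension $2$, hence depth $\ge1$. So the cokernel of $\alpha$ is torsion free. By Proposition \ref{prop:rank} its rank is that of $M$.

The completion of $\beta\alpha$ is a $G$-invariant element of $\Hom_A(\tS^\vee,M)\ho\BdR(-k-1)$. It is zero by (\ref{eq:tate}), so $\beta\alpha=0$. The map $\beta$ is generically surjective, because its reduction $\Psi$ is. Hence the induced map from the cokernel of $\alpha$ to $M\otimes\cO_{Z_r}$ is injective.

\medskip
\noindent{\bf Step 4.} {\it The image of $\beta$.} Let $J=\prod J_it^i\subset M_n[[t]]$ be the image of the completion of $\beta$ along $\Sp A_n$. By Theorem \ref{thm:dR} a) we have $J_0=M^0_n$.

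By Step 3, $J/tJ$ is the cokernel of $\alpha$ modulo $t$. So the middle cohomology of the complex $(\alpha,\beta)$ modulo $t$ is
$$\ker\bigl(J/tJ\to M_n\bigr)=\bigoplus_{i\ge1}(J_i/J_{i-1})\,t^i .$$
Over $A_C$ this complex is $\tS_C^\vee(k+1)\to V_C\to M_C$. Its first map is the restriction to $\tS^\vee\subset S^\vee$ of the first map of Theorem \ref{thm:dR} a). That theorem therefore gives an $A_C$-linear, $G$-equivariant isomorphism
$$\bigoplus_{i\ge1}(J_i/J_{i-1})\otimes_{A_n}A_C(i)\;\cong\;(S^\vee/\tS^\vee)_C(k+1).$$

The module $S^\vee/\tS^\vee$ is a sum, over the classical $\kappa$, of vector spaces over the residue field at $\kappa$ of dimension $\dim S^\ast_\kappa$. For a small open subgroup of $G$, the $\kappa$-part of the right side is a sum of copies of $C(j+1)$. For the same subgroup, the $i$-th term on the left is a sum of copies of $C(i)$.

It follows that, after localizing at $\kappa$, we have $J_i=J_{i-1}$ for $i\ne j+1$, and $J_{j+1}/J_j$ has the dimension of $(S_\kappa^\ast)_n$. By Proposition \ref{prop:dim} this is the dimension of $(Q_\kappa)_n$, which is the localization of $M_n/J_0$. So at $\kappa$ we have
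$$J_0=\cdots=J_j=M_n^0,\qquad J_{j+1}=M_n .$$
At the non-classical points of $U$ we already have $J_0=M_n$. Thus
$$M_n[[t]]/J=\bigoplus_\kappa(Q_\kappa)_n[t]/t^{j+1}.$$

By Lemma \ref{lem:gamma} b) the cokernel of $\beta$ is supported on $t=0$, so it equals $\bigoplus_\kappa Q_\kappa\otimes_A\cO_{Z_r}/t^{j+1}$. We have obtained an exact sequence of coherent sheaves on the quasi-Stein space $Z_r$. Taking global sections and letting $r\to1$ proves Theorem \ref{thm:main}. Completing along $\Sp A_n$ and extending scalars to $A\ho\BdR$ proves Theorem \ref{thm:dR} c). \qed

\subsection{Proof of Corollary \ref{cor:cris}.}

The rule $\ell\mapsto\ell\circ\rho$ maps $M^\vee$ to $\mathbf D_{\rm cris}(V^\vee)\subset\mathbf D_{\rm dR}(V^\vee)$ and carries $U_p^\vee$ to $\varphi$. It is injective by Theorem \ref{thm:dR} a).

Conversely, let $f\colon V\to(A\ho\BdR)[1/t]$ be $A$-linear and $G$-equivariant. By Lemma \ref{lem:unique} a) it has no pole. By (\ref{eq:two}) and (\ref{eq:tate}), its reduction modulo $t$ is $\ell\circ\Psi$ for some $\ell\in(M^0)^\vee$. Then $\ell_1=\Pi\ell$ lies in $M^\vee$, and $\Pi f=\ell_1\circ\rho$ by Lemma \ref{lem:unique} a). By Theorem \ref{thm:dR} c), the image of $V\ho\BdR$ under $\rho$ contains $t^mM$ for some $m$. So $t^m\ell_1(M)$ vanishes in $(A/\Pi)\otimes\BdR$. Hence $\ell\in M^\vee$ and $f=\ell\circ\rho$.

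The second isomorphism is proved in the same way. One uses $W^\vee=V(-k-1)$, replaces $(\rho,M^0,M)$ by $(\rho',S,\tS)$, and applies (\ref{eq:cokerprime}) in place of Theorem \ref{thm:dR} c). \qed

\section{Appendix: Two dimension formulas.}

Both formulas are consequences of the control theorems of Coleman and Stevens; compare \cite[\S3]{Bl}. We include the arguments because we need them for all weights and characters.

\begin{proposition}\label{prop:rank}
For every weight $\kappa$ and every $h$ we have $\dim V_\kappa=\dim M_\kappa+\dim S_\kappa$.
\end{proposition}

\begin{proof}
Let $P_0$ and $P_1$ be the Fredholm series of $U_p$ on $K^0(\bD)$ and $K^1(\bD)$. Let $P_M$ and $P_S$ be those on overconvergent modular and cusp forms of weight $k+2$. Their coefficients are analytic functions on the whole weight space, with integral values at integer weights. Since $\rH^0(Y,\bD_\kappa)=0$, it is enough to prove that $P_1=P_0P_MP_S$.

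Consider an integer weight $n\ge1$ and slopes $<n+1$. In this range $\rH^1(Y,\bD_n)$ is $\rH^1(Y,\Sym^nT_pE)$ by Stevens' theorem, and overconvergent forms are classical by \cite{Co1}. By the classical Eichler-Shimura isomorphism the two sides have the same factors of slope $<n+1$. So they are congruent modulo $p^{n+1}$ at $n$.

Take $n=n_0+(p-1)p^m$ and let $m\to\infty$. We get equality at every integer $n_0$, and the integers are Zariski dense in the weight space.
\end{proof}

\begin{proposition}\label{prop:dim}
For every classical $\kappa$ we have $\dim Q_\kappa=\dim S_\kappa^\ast$.
\end{proposition}

\begin{proof}
If $h<j+1$ both sides vanish by \cite{Co1}, \cite{Co2}. Assume that $h\ge j+1$. Let $\nu$ be the number of cusps of $X_1(N)$. Put $e=1$ if $\kappa$ is the trivial character, and $e=0$ otherwise.

In every weight, the quotient of overconvergent modular forms by cusp forms has dimension $\nu$ and slope $0$. By Proposition \ref{prop:rank},
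$$\dim V_\kappa=2\dim M_\kappa-\nu,\qquad\dim\rH^1(Y,\bD_{\kappa^\ast})^{\le h-j-1}=2\dim S^\ast_\kappa+\nu .$$
Let $Y_s$ and $\bL$ be as in \S\ref{sec:classical}. The classical Eisenstein series of finite slope on $Y_s$, of weight $j+2$ and character $\psi$, contribute $\nu$ dimensions in slope $0$ and $\nu-e$ in slope $j+1$. So
$$\dim\rH^1(Y_s,\bL)^{\le h}=2\dim M_\kappa^{\cl}-2\nu+e,\qquad\dim\rH^0(Y_s,\bL)^{\le h}=e .$$
On $Y_s$ the modules $\bD_\kappa$ and $\bD_{\kappa^\ast}$ are the twists by $\psi(d)$ of the modules of weights $j$ and $-j-2$. The BGG sequence for the latter (see \cite[\S3.2]{Bl}) gives an exact sequence
$$0\to\rH^0(Y_s,\bL)^{\le h}\to\rH^1(Y_s,\bD_{\kappa^\ast})^{\le h-j-1}\to\rH^1(Y_s,\bD_\kappa)^{\le h}\to\rH^1(Y_s,\bL)^{\le h}\to0 .$$
As in \S\ref{sec:classical}, the two middle terms may be computed on $Y$. The alternating sum of the dimensions is $2(\dim M_\kappa-\dim M_\kappa^{\cl}-\dim S^\ast_\kappa)$, and it vanishes.
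\end{proof}

\end{document}
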